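\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\I}{\mathbf I}
\newcommand{\oo}{\mathfrak o}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Non-Spherical Collapsing Rings for the Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider collapsing ring singularities of the mass-supercritical, energy-subcritical focusing Schr\"odinger equation without any symmetry assumption. We prove that a closed submanifold is the shape of such a singularity if and only if it is stationary for an explicit weighted volume. We also show that every closed embedded minimal submanifold of a round sphere occurs, for a range of exponents, and that the cubic equation in $\R^3$ has a solution which collapses along a torus.
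\end{abstract}

\maketitle

\section{Introduction}\label{sec01}

Describing how singularities form is a central problem for the focusing nonlinear Schr\"odinger equation. Blow-up has long been known from the virial identity \cite{G}, but above the mass-critical exponent only a few mechanisms are understood. In one of them, the collapsing ring, the whole mass gathers in a thin layer whose cross-section is a lower-dimensional soliton, while the layer shrinks to a point. This paper determines the shapes that such a layer can have.

We first recall the earlier work. Self-similar blow-up for slightly supercritical exponents was obtained in \cite{MRS1}. Solutions which blow up on a fixed sphere or circle were constructed, under symmetry, in \cite{R,RS,HR,Z}. Collapsing rings were predicted and computed by Fibich, Gavish, and Wang \cite{FGW}. Their existence was proven by Holmer, Perelman, and Roudenko \cite{HPR} for the cubic equation in $\R^3$, and by Merle, Rapha\"el, and Szeftel \cite{MRS2} for all mass-supercritical, energy-subcritical powers $p<5$. These solutions are radial, and the non-radial case is raised in the comments of \cite{MRS2}. To our knowledge, no collapsing solution with a shape other than a round sphere has been constructed for this equation. For a collapsing tube in the heat equation, under symmetry, see \cite{DMWZ}.

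Our first theorem states that a closed submanifold $\Sigma$ of the unit ball, of any codimension, is the shape of a collapsing solution precisely when it is stationary for $\int_\Sigma(1-|X|^2)^\sigma$, where $\sigma$ depends on the power and the codimension. No symmetry, analyticity, or nondegeneracy of $\Sigma$ is assumed. The second theorem provides examples. They include surfaces of every genus in $\R^4$ and a torus for the cubic equation in $\R^3$. The functional is that of Ambrosetti, Malchiodi, and Ni \cite{AMN} for the potential $1-|X|^2$. For standing waves concentrating on its critical points, see \cite{DKW,MSY}.

The main obstacle is that a soliton layer is unstable with respect to perturbations which vary along the layer \cite{ZR,RT}. Let $h$ be the ratio of its thickness to its diameter, so that $h\to0$ at the blow-up time. In the time variable $-\log h$, the unstable modes grow at a rate of order $1/h$, in both time directions, and their number tends to infinity. Radial symmetry removes these modes. This is what makes the energy--Morawetz functional of \cite{MRS2} coercive and allows the flow to be integrated backward from the singularity. Without symmetry, that approach amplifies errors by $e^{C/h}$.

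We therefore do not solve a Cauchy problem. We prove a weighted space-time estimate for the linearized operator which loses only a power of $h$, and we solve the linearized equation by duality, as in the theory of local solvability \cite{H}. The estimate has three ingredients. First, a virial identity shows that the time average of the indefinite linearized energy is essentially twice its nonnegative part. Second, the tangential kinetic energy carries the decreasing factor $h^2$. This yields a term of good sign, which controls the modes passing from stability to instability. Third, the remaining low modes obey an autonomous system of mixed type on $\R\times\Sigma$, and we choose the weight to avoid its indicial roots, in the manner of \cite{AN}. The expansion to all orders is modeled on \cite{MRS2,MM}.

Section~\ref{sec02} introduces the rescaled equation. Section~\ref{sec03} contains the theorems and reduces the existence assertion to Lemma~\ref{L01}. The approximate solution is built in Section~\ref{sec04}, the quadratic forms are estimated in Section~\ref{sec05}, and the weighted estimate and Lemma~\ref{L01} are proven in Section~\ref{sec06}. Section~\ref{sec07} shows that stationarity is necessary, and Section~\ref{sec08} constructs the examples.

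\section{Set-up}\label{sec02}

We study
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-1}u,
\end{equation}
in $\R^n$ for $t<0$, with blow-up at $t=0$. Let $\Sigma$ be a smooth compact embedded submanifold, without boundary, of the open unit ball. It has dimension $k\ge1$, codimension $m=n-k\ge1$, and mean curvature vector $H$ (the trace of the second fundamental form). We assume
\begin{equation}\label{range}
1+\frac4n<p<\min\Bigl\{1+\frac4m,\ 1+\frac4{n-2}\Bigr\},
\end{equation}
where $4/0=\infty$, and we set
\[
\mu=\frac4{p-1}-m\in(0,k),\qquad \alpha=\frac\mu k,\qquad \sigma=1+\frac\mu2,\qquad \beta=\frac{2(1-\alpha)}{\sqrt\alpha}.
\]
The thickness, the size, and the aspect ratio of the layer, and the rescaled time, are
\[
\lambda=\Bigl(\frac{2(1+\alpha)}{\sqrt\alpha}|t|\Bigr)^{1/(1+\alpha)},\qquad r=\lambda^\alpha,\qquad h=\frac\lambda r,\qquad \tau=-\log h .
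\]
We write $O(h^{a-})$ for $O(h^a\tau^K)$ with some $K$. All inner products are real, $\ip{f,g}=\operatorname{Re}\int f\bar g$, and $\|\cdot\|$ is the $L^2$ norm.

Let $Q_\omega$ be the positive radial $H^1$ solution of $\Delta_yQ-\omega Q+Q^p=0$ in $\R^m$. Scaling and the Pohozaev identities give
\begin{equation}\label{Poh}
\|Q_\omega\|^2=\omega^{\sigma-1}\|Q_1\|^2,\qquad
\frac2m\|\partial_yQ_\omega\|^2=\frac{p-1}{p+1}\int Q_\omega^{p+1}=\frac\omega\sigma\|Q_\omega\|^2 .
\end{equation}
Also, $Q_1$ is comparable to $\ip{y}^{-(m-1)/2}e^{-|y|}$, and its derivatives are $O(Q_1)$. Put
\[
Lw=(-\Delta_y+\omega-F'(Q))w=L_+\operatorname{Re}w+iL_-\operatorname{Im}w .
\]
We use the following results of \cite{Kw,W}, the coercivity of $L_+$ being a consequence of $p<1+4/m$. The kernel of $L$ is
\[
\cN=\{iaQ+b\cdot\partial_yQ: a\in\R,\ b\in\R^m\},
\]
and, with $\Pi$ denoting the orthogonal projection on $\cN$,
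\begin{equation}\label{coer}
\ip{Lw,w}\ge c\|w\|^2-C\|\Pi w\|^2-C\ip{w,Q}^2 .
\end{equation}
The inverse $L^{-1}$ is taken on $\cN^\perp$. We have $i\cN\subset\cN^\perp$, and the function $S=-\partial_\omega Q_\omega$ satisfies
\begin{equation}\label{gen}
L_+S=Q,\qquad \ip{S,Q}<0,\qquad L_-(yQ)=-2\partial_yQ .
\end{equation}

A point near $\Sigma$ is written as $X=\theta+\xi$, with $\theta\in\Sigma$ and $\xi\in N_\theta\Sigma$. Let $V_0(X)=1-|X|^2$. From now on, $\omega=V_0(\theta)$ and $Q=Q_\omega$, so that $\cN$ is a bundle over $\Sigma$ isomorphic to $\R\oplus N\Sigma$. Fix a smooth cutoff $\chi_0(|\xi|)$, which equals $1$ near $\Sigma$ and is supported in a thin tube. The collapsing layer with shape $\Sigma$ is
\[
u_\Sigma(t,x)=\lambda^{-2/(p-1)}\chi_0\,Q\Bigl(\frac\xi h\Bigr)\exp\Bigl(\frac ih\Bigl(\frac1\beta-\frac{\sqrt\alpha}2|X|^2\Bigr)\Bigr),\qquad X=\frac xr .
\]
For a round sphere, this agrees to leading order with the profile of \cite{FGW,MRS2}, up to the symmetries of \eqref{NLS}.

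\subsection{Reformulation}
We have $\lambda^2r\ddot r=-4$, $r\dot r=-2\sqrt\alpha/h$, $\lambda^2\dot\tau=\beta h$, and $\lambda^2r^{-n(p-1)/2}=h^{m(p-1)/2}$. Hence the substitution
\begin{equation}\label{lens}
u=r^{-n/2}\exp\Bigl(\frac ih\Bigl(\frac1\beta-\frac{\sqrt\alpha}2|X|^2\Bigr)\Bigr)v(\tau,X)
\end{equation}
turns \eqref{NLS}, multiplied by $\lambda^2$, into
\begin{equation}\label{veq}
i\beta h\partial_\tau v+h^2\Delta_Xv-V_0v+F_h(v)=0,\qquad F_h=h^{m(p-1)/2}F .
\end{equation}
Next, choose a smooth real function $\Phi(X)$ as follows. It equals $-\beta|\xi|^2/4$ in a thin tube containing the support of $\chi_0$, and it is cut off to zero in a slightly larger tube. To this we add $\sqrt\alpha|X|^2/2$ times a radial cutoff, which vanishes on a ball containing the tubes and equals $1$ outside a ball of radius less than $1$. For thin tubes,
\[
V=V_0+\beta\Phi+|\nabla_X\Phi|^2
\]
is bounded below by a positive constant. It equals $V_0$ near $\Sigma$ and $1$ outside the unit ball. With $v=e^{i\Phi/h}z$, we obtain
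\begin{equation}\label{zeq}
i\beta hDz+h^2\Delta_Xz-Vz+F_h(z)=0,
\end{equation}
where $D=\partial_\tau+B\cdot\nabla_X+\frac12\dive B$ and $B=2\nabla_X\Phi/\beta$. Note that $D-\partial_\tau$ is skew-symmetric and that $B=-\xi$ near $\Sigma$.

\subsection{Layer coordinates}
Let $A_\xi$ be the shape operator. In the tube, $dX=J\,d\theta\,d\xi$ with $J=\det(I-A_\xi)=1-H\cdot\xi+O(|\xi|^2)$. There we identify a function $z$ with
\[
(\theta,y)\mapsto(h^mJ)^{1/2}z(\theta+hy),
\]
which preserves the $L^2$ norm. Let $\nabla$ be the horizontal gradient on $N\Sigma$ for the normal connection, and let $\Delta_\Sigma=\nabla\cdot\nabla$. In these coordinates,
\[
D=\partial_\tau,\qquad h^2\Delta_X=\Delta_y+h^2\nabla\cdot G\nabla+h^2q,\qquad F_h=\kappa F .
\]
Here $G=(I-A_\xi)^{-2}$, $\kappa=J^{-(p-1)/2}$, and $q$ are smooth functions of $(\theta,\xi)$, evaluated at $\xi=hy$.

\section{The main results}\label{sec03}

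The first theorem characterizes the possible shapes.

\begin{Theorem}\label{T01}
Assume \eqref{range}. There exist $t_0<0$ and a solution $u\in C([t_0,0),H^1(\R^n))$ of \eqref{NLS} such that
\begin{equation}\label{conv}
\|u-u_\Sigma\|^2+\lambda^2\|\nabla_x(u-u_\Sigma)\|^2+\lambda^2\|u-u_\Sigma\|_{L^{p+1}}^{p+1}\to0\qquad\text{as }t\to0
\end{equation}
if and only if $\Sigma$ is stationary for $\int_\Sigma(1-|X|^2)^\sigma$, that is,
\begin{equation}\label{prof}
(1-|X|^2)H+2\sigma X^\perp=0\qquad\text{on }\Sigma .
\end{equation}
In this case, $u$ may be chosen so that the left side of \eqref{conv} is $O(h^{2-})$.
\end{Theorem}

By \eqref{conv}, the norm $\|\nabla_xu(t)\|$ is comparable to $|t|^{-1/(1+\alpha)}$, and
\[
r^n|u(t,rX)|^2\,dX\rightharpoonup\|Q_1\|^2(1-|X|^2)^{\mu/2}\,d\mathcal H^k|_\Sigma .
\]
Thus the entire mass collapses to the origin along $r(t)\Sigma$. The second theorem provides solutions of \eqref{prof}.

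\begin{Theorem}\label{T02}
Assume \eqref{range}.

(i) Every closed embedded minimal $k$-dimensional submanifold of $S^{n-1}$, dilated by the factor $(k/(k+2\sigma))^{1/2}$, satisfies \eqref{prof}.

(ii) If $n\ge3$ and $m=1$, then \eqref{prof} has an embedded solution diffeomorphic to $S^1\times S^{n-2}$.
\end{Theorem}

The range \eqref{range} is nonempty for all $k,m\geq1$. Applying (i) to Lawson's surfaces \cite{La}, we obtain collapsing surfaces of every genus for $n=4$ and $2<p<3$. By (ii), the cubic equation in $\R^3$ has a solution which collapses along a torus of size $|t|^{1/3}$ and thickness $|t|^{2/3}$. We make no claim about the stability or the uniqueness of these solutions.

The existence assertion of Theorem~\ref{T01} rests on the following lemma.

\begin{Lemma}\label{L01}
Assume \eqref{range} and \eqref{prof}. There is a smooth function $u_a$, defined for $t<0$ near $0$ and supported in $\{|x|<1\}$, with the following properties.

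(i) With $u=u_a$, the left side of \eqref{conv} is $O(h^{2-})$. The residual $R_a=i\partial_tu_a+\Delta u_a+F(u_a)$ is $O(|t|^\infty)$ in $H^1$.

(ii) The potential $F'(u_a)$ is smooth, and each spatial derivative of $u_a$ and $F'(u_a)$ is bounded by a power of $1/|t|$. For each $\gamma\in(0,1)$, we have $|\nabla_xu_a|\lesssim|t|^{-K}|u_a|^{1-\gamma}$ with some $K$.

(iii) There is $K$ such that, for all large $\nu$ and all $t_0$ sufficiently close to $0$, the equation
\begin{equation}\label{lin}
i\partial_tw+\Delta w+F'(u_a)w=f\qquad\text{on }(t_0,0)\times\R^n
\end{equation}
has a solution, depending real-linearly on $f$, with
\[
\||t|^{K-\nu}w\|_{L^2H^{-1}}\le C_\nu\||t|^{-\nu}f\|_{L^2H^{-1}} .
\]
\end{Lemma}

\begin{proof}[Proof of existence in Theorem~\ref{T01} given Lemma~\ref{L01}]
Fix $0<\gamma\le\min\{1,p-1\}/2$. In this proof, $K$ denotes exponents which do not depend on $\nu$. Let $\mathsf S$ be the intersection of $L^\infty L^2$ with the two Strichartz spaces $L^{q}L^{s+2}$, where $s\in\{\gamma,p-1\}$ and $2/q=n/2-n/(s+2)$. Let $\mathsf S'$ be the sum of the dual Strichartz spaces. For $j=0,1$, set
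\[
\|w\|_{j,\nu}=\sup_{t_0\le t<0}|t|^{-\nu}\sum_{|a|\le j}\|\partial_x^aw\|_{\mathsf S((t,0))},
\]
and define $\|f\|'_{j,\nu}$ in the same way with $\mathsf S'$. Powers of $|t|$ are moved through these norms by summing over dyadic intervals.

We first construct, for large $\nu$, a linear solution operator $\mathcal G$ for \eqref{lin} with
\begin{equation}\label{G}
\|\mathcal Gf\|_{j,\nu-K}\lesssim\|f\|'_{j,\nu},\qquad j=0,1 .
\end{equation}
Let $\mathcal Tf=i\int_t^0e^{i(t-s)\Delta}f(s)\,ds$. The Strichartz estimates \cite{C} give $\|\mathcal Tf\|_{j,\nu}\lesssim\|f\|'_{j,\nu}$. Let $w'$ be the solution from Lemma~\ref{L01}(iii) with right side $f'=-F'(u_a)\mathcal Tf$ and a weight reduced by $K$. Since $w'$ tends to zero along a sequence of times, $w'=\mathcal T(f'-F'(u_a)w')$. Recall the local smoothing estimate \cite{CS},
\[
\|\zeta e^{it\Delta}g\|_{L^2((-1,1),H^{a+1/2})}\lesssim\|g\|_{H^a},\qquad\zeta\in C_c^\infty,\quad a\in\R .
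\]
Together with Minkowski's inequality, it improves the regularity of $F'(u_a)w'$ by half a derivative at the cost of a factor $|t|^{-K}$. After at most four steps, $F'(u_a)w'$ is controlled in a weighted $L^2H^j$ norm. The Strichartz estimates then give \eqref{G} for $\mathcal Gf=\mathcal Tf+w'$.

Now let $\mathcal M(w)=F(u_a+w)-F(u_a)-F'(u_a)w$. With $W=|w|+|\tilde w|$, we have
\begin{align*}
|\mathcal M(w)-\mathcal M(\tilde w)|&\lesssim|t|^{-K}(W^\gamma+W^{p-1})|w-\tilde w|,\\
|\nabla_x\mathcal M(w)|&\lesssim|t|^{-K}(|w|^\gamma+|w|^{p-1})(|w|+|\nabla_xw|).
\end{align*}
The only term that needs comment is $(F'(u_a+w)-F'(u_a)-F''(u_a)w)\nabla_xu_a$, on the set $u_a\neq0$. By (ii), it is $O(|t|^{-K}|u_a|^{p-1-2\gamma}|w|^{1+\gamma})$ if $|w|\le|u_a|/2$, and $O(|t|^{-K}|w|^{p-\gamma})$ otherwise.

For $s\in\{\gamma,p-1\}$, H\"older's inequality and the embedding $H^1\subset L^{s+2}$ give
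\[
\||w|^s\tilde w\|_{\mathsf S'}\lesssim\|w\|_{L^\infty H^1}^s\|\tilde w\|_{\mathsf S}.
\]
Thus, on the ball $\|w\|_{1,\nu}\le1$, the map $\mathcal M$ gains the factor $|t|^{\gamma\nu-K}$, both in the $H^1$-level bound and in the $L^2$-level Lipschitz bound. Take $\nu$ large, use \eqref{G} with the weight $(1+\gamma)\nu-K$, and take $|t_0|$ small. Then $w\mapsto-\mathcal G(R_a+\mathcal M(w))$ maps the ball to itself and is a contraction for $\|\cdot\|_{0,\nu}$. As in \cite{Ka}, the ball is complete in this metric. The fixed point yields a solution $u=u_a+w\in C([t_0,0),H^1)$ with $\|w\|_{H^1}\lesssim|t|^\nu$, and \eqref{conv} follows from (i).
\end{proof}

In Sections~\ref{sec04}--\ref{sec06}, we assume \eqref{prof}.

\section{The approximate solution}\label{sec04}

\subsection{Operators on the cylinder}
We call an operator on sections of $\R\oplus N\Sigma$ over $\R\times\Sigma$ \emph{admissible} if it has the form
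\[
\cP=M_1(\Delta_\Sigma+M_2\partial_\tau^2)+\cP_1 .
\]
Here, on each of the two summands, $M_1$ and $M_2$ are smooth real functions of $\theta$ with a strict constant sign, and $\cP_1$ is a real first-order operator with smooth coefficients independent of $\tau$. We obtain $\cP(s)$ by replacing $\partial_\tau$ with $s\in\mathbb C$.

\begin{Lemma}\label{L02}
If $\cP$ is admissible, then $\cP(s)\colon H^{a+2}(\Sigma)\to H^a(\Sigma)$ is invertible for $s$ outside a discrete set, and the inverse is meromorphic. If $f$ is $h^j$ times a polynomial in $\tau$ with smooth coefficients, then $\cP e=f$ has a solution of the same form.
\end{Lemma}

\begin{proof}
The family $\cP(s)$ is holomorphic and elliptic of index zero. Let $s=Re^{i\pi/4}$. Pair $(\Delta_\Sigma+iR^2M_2)e=f$ with $e$ on each summand, and take the real and imaginary parts. This gives $R^2\|e\|+R\|\nabla e\|\lesssim\|f\|$. Since $\|\cP_1(s)e\|\lesssim R\|e\|+\|\nabla e\|$, the operator $\cP(s)$ is injective for large $R$. The first assertion follows from the analytic Fredholm theorem. For $f=e^{-j\tau}\tau^lf_0$, take the real part of the residue of $l!(s+j)^{-l-1}e^{s\tau}\cP(s)^{-1}f_0$ at $s=-j$.
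\end{proof}

\subsection{The formal expansion}
Let $\cY$ be the space of smooth functions on $N\Sigma$ each of whose derivatives is $O(\ip{y}^Ke^{-\sqrt\omega|y|})$ for some $K$. The operator $L^{-1}$ preserves $\cY\cap\cN^\perp$. Indeed, a scaling and a local orthonormal frame reduce this to $\omega=1$, with $\theta$ as a parameter. Then $w=L^{-1}f$ is bounded and satisfies $w=(1-\Delta_y)^{-1}(f+F'(Q)w)$. Each iteration of this identity improves the exponential decay rate by $p-1$, until the bound $\ip{y}^Ke^{-|y|}$ is reached. Derivatives are treated in the same way. Note also that the Taylor coefficients of $F(Q+\sum_j h^jU_j)$ belong to $\cY$ if the $U_j$ do, because they are $Q^p$ times polynomials in $U_j/Q$ and $\bar U_j/Q$.

We seek $z=e^{i\varphi/h}U(\tau,\theta,y-\psi/h)$, where $\varphi(\tau,\theta)$ is real and $\psi(\tau,\theta)$ is a normal field. Put $\varphi^\bullet=\partial_\tau\varphi+\varphi$, and similarly for $\psi$. Then \eqref{zeq} becomes $\cE=0$, where
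\begin{equation}\label{E}
\begin{split}
\cE={}&i\beta h\partial_\tau U-\beta\varphi^\bullet U-i\beta\psi^\bullet\cdot\partial_yU+\Delta_yU\\
&+\cD\cdot G\cD U-(V_0-h^2q)U+\kappa F(U).
\end{split}
\end{equation}
Here $\cD=h\nabla+i\nabla\varphi-\nabla\psi\cdot\partial_y$, and the coefficients are evaluated at $\xi=hy+\psi$. Denote
\[
\cK_{\varphi,\psi}[U]=-\beta\varphi^\bullet U-i\beta\psi^\bullet\cdot\partial_yU-(\psi\cdot\nabla_XV_0)U+\frac{p-1}2(H\cdot\psi)F(U),
\]
with $\nabla_XV_0$ evaluated at $\theta$. The function $\cK_{\varphi,\psi}[Q]$ has an even real part and an odd imaginary part, so it lies in $\cN^\perp$.

\begin{Lemma}\label{L03}
The equation $\cE=0$ has a formal solution
\[
(\varphi,\psi)=\sum_{j\ge2}h^j(\varphi_j,\psi_j),\qquad U=Q+\sum_{j\ge1}h^jU_j,
\]
whose coefficients are polynomials in $\tau$, with values in smooth sections and in $\cY$, respectively. The function $U_1$ is real, odd in $y$, and independent of $\tau$. Moreover,
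\begin{equation}\label{U2}
h^2U_2=h^2U_2^0+L^{-1}\cK_{h^2\varphi_2,h^2\psi_2}[Q],
\end{equation}
where $U_2^0$ is independent of $\tau$.
\end{Lemma}

\begin{proof}
Begin with $\varphi=0$ and $\psi=0$. At order $h$, we need
\[
LU_1=-(y\cdot\nabla_XV_0)Q+\frac{p-1}2(H\cdot y)Q^p .
\]
By \eqref{Poh}, the product of the right side with $b\cdot\partial_yQ$ is $\frac12\|Q\|^2\,b\cdot(\nabla_XV_0-\omega H/\sigma)$. It vanishes by \eqref{prof}, and thus $U_1$ exists. At order $h^2$, the source is the sum of $-i\beta U_1$ and a real even function. It lies in $\cN^\perp$, which determines $U_2^0$.

Assume that the first nonzero term of $\cE$ is $h^j\cE_j$, with $j\ge3$. Add to $(\varphi,\psi)$ an increment $(\varphi',\psi')$ equal to $h^{j-1}$ times a polynomial in $\tau$, and add $L^{-1}\cK_{\varphi',\psi'}[Q]+h^jU'$ to $U$. The terms of order $h^{j-1}$ cancel. The terms which are quadratic in the increments have order at least $2j-2\ge j+1$. The linear terms involving the previous $\varphi$, $\psi$, or $U-Q-hU_1$ also have order at least $j+1$. Therefore, the term of order $j$ changes by $h\mathcal A(\varphi',\psi')-h^jLU'$, where $\mathcal A$ is a linear differential operator with coefficients in $\cY$, independent of $\tau$ and $j$. By \eqref{gen}, its second-order part is
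\[
i(\Delta_\Sigma\varphi')Q-i\beta^2(\partial_\tau^2\varphi')S-(\Delta_\Sigma\psi')\cdot\partial_yQ-\frac{\beta^2}2(\partial_\tau^2\psi'\cdot y)Q .
\]
Since $\ip{S,Q}<0$ and $\ip{y_aQ,\partial_{y_b}Q}=-\frac12\delta_{ab}\|Q\|^2$, the operator $\Pi\mathcal A$ is admissible. We solve $\Pi\mathcal A(\varphi',\psi')=-h^{j-1}\Pi\cE_j$ by Lemma~\ref{L02}, and then remove the component in $\cN^\perp$ by the choice of $U'$. Only the step $j=3$ changes $U_2$, which gives \eqref{U2}.
\end{proof}

\subsection{Summation and the linearized operator}
Multiply the $j$-th terms of the series by cutoffs in $\tau$ which switch on sufficiently late. As in Borel's lemma, this produces smooth $\varphi$, $\psi$, and $U$ having the above expansions on $\{|y|\le2\tau^2\}$. The remainder after order $l$, with all its derivatives, is $O(h^{(l+1)-})$ for $\varphi$ and $\psi$, and $O(h^{(l+1)-})Q$ for $U$. In particular, $U=Q(1+O(h^{1-}))$ and $\cE=O(h^\infty)$ on this set.

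Let $\chi=\chi_*(|y|/\tau^2)$, where $0\le\chi_*\le1$ equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and has smooth positive powers. For instance, take $\chi_*(s)=\exp(-e^{-1/(s-1)}/(2-s))$ on $(1,2)$. Set $Z=\chi U$. Then $F(Z)=\chi^pF(U)$ and $F'(Z)=\chi^{p-1}F'(U)$ are smooth. We repeatedly use that $\nabla\chi=0$, and that all positive powers of $Q$ are $O(h^\infty)$ where $\chi\ne1$.

To extend the modulation to $\R^n$, let $\Theta(X)=X+\chi_0\psi$, and define a unitary operator $\mathcal U(\tau)$ by
\[
|\det\nabla_X\Theta|^{1/2}(\mathcal Uw)\circ\Theta=e^{i\chi_0\varphi/h}w .
\]
The substitution $z=\mathcal Uw$ turns \eqref{zeq} into
\begin{equation}\label{weq}
i\beta hDw+h^2\Delta_Xw-Vw-\mathcal Rw+\tilde\kappa F_h(w)=0 .
\end{equation}
Here $\tilde\kappa=1+O(h^{2-})$, and $\mathcal R$ is a symmetric operator of order two in $h\nabla_X$. Its coefficients are supported in the tube and are $O(h^{2-})$ with all derivatives. Where $\chi_0=1$, the left side of \eqref{weq} is \eqref{E}. Hence $Z$ solves \eqref{weq} up to $O(h^\infty)$. The linearization at $Z$ is $hP$, where
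\[
P=i\beta D-h^{-1}\cL,\qquad \cL=-h^2\Delta_X+V+\mathcal R-\tilde\kappa F_h'(Z).
\]
The real-linear operator $\cL$ is symmetric in space, and $P$ is symmetric in space-time.

On the support of $\chi$, we have $\cL=\cL^y-\cD\cdot G\cD$, where $\cL^y$ acts only in $y$, and
\begin{equation}\label{Dexp}
G=I+O(h^{1-}),\qquad \cD=h\nabla+O(h^{2-})+O(h^{2-})\partial_y .
\end{equation}
For $f\in\cY$,
\begin{equation}\label{Lexp}
\cL^y(\chi f)=\chi\bigl(L+hL_1+h^2L_2+h^2L^\sharp\bigr)f+O(h^{3-})\qquad\text{in }L^2_y .
\end{equation}
The operators $L_1$ and $L_2$ are independent of $\tau$. The operator $L^\sharp$ is polynomial in $\tau$, and it collects the contributions of $\varphi_2$, $\psi_2$, and $\tilde U=U_2-U_2^0$. These expansions may be differentiated in $\tau$.

\begin{Lemma}\label{L04}
We have $\Pi L_1\Pi=0$ and $\Pi L^\sharp\Pi=0$.
\end{Lemma}

\begin{proof}
The operator $L_1$ multiplies the real and the imaginary parts by real odd functions, so the first identity follows by parity. For the second, fix $(\tau,\theta)$ and let
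\[
\cE^s(U)=\Delta_yU-\omega U+F(U)+sh^{-2}\cK_{h^2\varphi_2,h^2\psi_2}[U].
\]
By \eqref{U2}, we have $\cE^s(Q+s\tilde U)=O(s^2)$ as formal series in $s$. The linearization at $Q+s\tilde U$ is $-L-sL^\sharp+O(s^2)$. Since $\cE^s$ commutes with phase rotations and translations, we get
\[
(L+sL^\sharp)\Gamma(Q+s\tilde U)=O(s^2),\qquad\Gamma\in\{i,\partial_{y_a}\}.
\]
Thus $L^\sharp\Gamma Q=-L\Gamma\tilde U\in\cN^\perp$.
\end{proof}

\section{Estimates on the quadratic forms}\label{sec05}

Let $w$ be smooth and compactly supported. Subscripts $1$ and $2$ indicate the real and imaginary parts. Write $\|w\|_h^2=\|w\|^2+\|h\nabla_Xw\|^2$, and decompose
\[
w=\chi g+w^\perp,\qquad g=\Pi(\chi w).
\]
For each $\tau$, set
\[
M=h^2\|w\|^2,\qquad T=\|\chi h\nabla w\|^2,\qquad Y_j=\|w_j^\perp\|_h^2,\qquad E=M+T+Y_1+Y_2 .
\]
Since the commutator $[\nabla,\Pi]$ is bounded, we have
\begin{equation}\label{basic}
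\|hg\|^2\lesssim M,\qquad \|h\nabla g\|^2\lesssim T+M,\qquad h^2\|w\|_h^2\lesssim E .
\end{equation}
Also, $\Pi(\chi w^\perp)=\Pi((1-\chi^2)g)$ is $O(h^\infty)\|g\|$.

We denote by $\oo$ any quantity with the following property: for every $\eta>0$, there are $C_\eta$ and $\tau_\eta$, independent of $w$, such that
\[
|\oo|\le\eta E+C_\eta M,\qquad\tau\ge\tau_\eta .
\]
Examples are $(ME)^{1/2}$ and $h^{1/2}E$. Finally, let $d=\min\{1,\operatorname{dist}(X,\Sigma)\}$, and put
\begin{gather*}
A_1=\ip{\cL w,w_1},\qquad A_2=\ip{\cL w,iw_2},\qquad \mathcal F=\int d\,(|w^\perp|^2+|h\nabla_Xw^\perp|^2),\\
\rho=\int\chi w_1Q\,dy,\qquad a=\int\chi w_2S\,dy .
\end{gather*}
Since $Q\in\cN^\perp$, we have $\|\rho\|^2\lesssim E$.

\begin{Lemma}\label{L05}
There are $c,C>0$ such that, for large $\tau$,
\begin{gather}
cY_2+\oo\le A_2\le C(T+Y_2)+\oo,\qquad A_1\ge cY_1-C\|\rho\|^2+\oo,\label{F1}\\
\ip{[D,\cL]w,w}\le-2T+C\mathcal F+\oo,\label{F2}\\
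\bigl|\ip{\cL w,\chi(iaQ-\rho S)}+\|\rho\|^2\bigr|\le CT+\oo,\label{F3}\\
|\ip{\cL w,f}|\le CE^{1/2}\|f\|_h,\qquad f\in H^1 .\label{F4}
\end{gather}
\end{Lemma}

\begin{proof}
Let $e$ and $e'$ be sections of $\cN$ obeying the same bounds as $g$ in \eqref{basic}. By \eqref{Lexp},
\begin{equation}\label{Le}
\cL^y(\chi e)=\chi(hL_1+h^2L^\sharp)e+O(h^2)\|e\|\qquad\text{in }L^2 .
\end{equation}
The product of \eqref{Le} with $w_1^\perp$ or $iw_2^\perp$ is $O((ME)^{1/2})$. By Lemma~\ref{L04}, its product with $\chi e'$ is $O(M)$. Using \eqref{Dexp} for the tangential part, we get
\begin{equation}\label{cross}
\ip{\cL(\chi e),f}=\ip{\chi h\nabla e,h\nabla f}+\oo,\qquad f\in\{\chi e',\,w_1^\perp,\,iw_2^\perp\}.
\end{equation}
The operator $[D,\cL]$ is obtained by differentiating the coefficients of $\cL$ in layer coordinates with respect to $\tau$, and $\partial_\tau h^2=-2h^2$. Hence the same argument gives \eqref{cross} for $[D,\cL]$, with the leading term multiplied by $-2$.

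For $f\in\{w_1^\perp,iw_2^\perp\}$, the leading term in \eqref{cross} is itself $\oo$. Indeed, it equals $\ip{h\nabla e,h\nabla(\chi f)}$, and
\[
\|(I-\Pi)h\nabla e\|\lesssim M^{1/2},\qquad \|\Pi h\nabla(\chi f)\|\lesssim hE^{1/2}.
\]
In the same way,
\begin{equation}\label{Tsplit}
T=\|h\nabla g\|^2+\|\chi h\nabla w^\perp\|^2+\oo .
\end{equation}

Proof of \eqref{F1}: For real $f$, let
\[
\mathfrak q_j(f)=\|h\nabla_Xf\|^2+\int\bigl(V-p_j(\chi Q)^{p-1}\bigr)f^2,\qquad p_1=p,\quad p_2=1 .
\]
With respect to $\|\cdot\|_h$, the form of $\cL$ differs from $\mathfrak q_1\oplus\mathfrak q_2$ by $O(h^{1-})$. Therefore,
\[
A_j=\|h\nabla g_j\|^2+\mathfrak q_j(w_j^\perp)+\oo ,
\]
which gives the upper bound for $A_2$.

For the lower bounds, take a quadratic partition of unity in $|y|/\tau^2$ whose inner function equals $1$ on the support of $\chi$. The localization error is $O(\tau^{-4})\|f\|^2$. On the outer part, use $V\ge c$. On the inner part, discard the tangential gradient, use $V=\omega+O(h^{1-})$, and apply \eqref{coer} for each $\theta$. Since $\Pi(\chi w^\perp)=O(h^\infty)\|g\|$, we obtain
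\[
\mathfrak q_2(w_2^\perp)\ge c\|w_2^\perp\|^2+\oo,\qquad \mathfrak q_1(w_1^\perp)\ge c\|w_1^\perp\|^2-C\|\rho\|^2+\oo .
\]
As the potentials are bounded, we also have $\mathfrak q_j(f)\ge\|f\|_h^2-C\|f\|^2$. A convex combination of these inequalities proves \eqref{F1}.

Proof of \eqref{F2}: The terms involving $\chi g$ contribute $-2\|h\nabla g\|^2+\oo$. For $f=w^\perp$, integration by parts gives
\[
\ip{[D,-h^2\Delta_X]f,f}=-2h^2\ip{(I+\nabla_XB)\nabla_Xf,\nabla_Xf}+O(h)\|f\|_h^2 .
\]
The matrix $I+\nabla_XB$ is bounded, and near $\Sigma$ it equals the projection on $T_\theta\Sigma$ up to $O(d)$. Thus the right side is at most $-2\|\chi h\nabla w^\perp\|^2+C\mathcal F+\oo$. Next, $[D,V]=B\cdot\nabla_XV=O(d)$. The commutators of $D$ with $\mathcal R$ and with $\tilde\kappa F_h'(Z)$ are $O(h^{1-})$ as forms. We conclude by \eqref{Tsplit}.

Proof of \eqref{F3}: We have $\|ha\|^2\lesssim M$ and $\|h\nabla a\|^2+\|h\nabla\rho\|^2\lesssim T+M$. By \eqref{cross} with $e=iaQ$, we get $\ip{\cL w,\chi iaQ}=O(T)+\oo$. Since $\cL^y(\chi S)=\chi Q+O(h)$, we also have
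\[
\ip{w,\cL^y(\chi\rho S)}=\|\rho\|^2+O(h\|w\|\|\rho\|)=\|\rho\|^2+\oo .
\]
By \eqref{Dexp}, the tangential part of $\ip{w,\cL(\chi\rho S)}$ is $O(T)+\oo$.

Proof of \eqref{F4}: The form of $\cL$ is bounded with respect to $\|\cdot\|_h$, which takes care of $w^\perp$. For $\chi g$, use \eqref{Le}, \eqref{Dexp}, and \eqref{basic}.
\end{proof}

\section{The weighted estimate}\label{sec06}

For $N>0$, denote $\I[f]=\int f(\tau)e^{-2N\tau}\,d\tau$. We shall prove the following estimate.

\begin{Lemma}\label{L06}
For all sufficiently large $N$ outside a countable set, there are $\tau_0$ and $C$ such that
\[
\I[h^2\|w\|_h^2]\le C\,\I[h^{-2}\|Pw\|_h^2],\qquad w\in C_c^\infty((\tau_0,\infty)\times\R^n).
\]
\end{Lemma}

Put $f=hPw$, so that
\begin{equation}\label{Dw}
\beta hDw=-i(\cL w+f).
\end{equation}

\subsection{Energy and virial identities}
We first obtain the estimate with a lower-order term on the right.

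\begin{Lemma}\label{L07}
There is $N_0$ such that, for $N\ge N_0$ and $\tau_0$ sufficiently large depending on $N$,
\begin{equation}\label{Gar}
\I[E]\le C_N\,\I[M+h^{-2}\|Pw\|_h^2].
\end{equation}
\end{Lemma}

\begin{proof}
In this proof, $\oo$ denotes a quantity which, for every $\eta>0$, is bounded by
\[
\eta\,\I[E]+C_{\eta,N}\,\I[M+h^{-2}\|Pw\|_h^2]
\]
when $\tau_0$ is large depending on $\eta$ and $N$. By \eqref{basic}, the quantity $\I[\|w\|_h\|Pw\|_h]$ is of this type, and this covers all the terms containing $f$ below. We claim that
\begin{align}
\I[A_1]&=\I[A_2]+\oo,\label{I1}\\
\I[\mathcal F]&\le C\,\I[Y_2]+\oo,\label{I2}\\
\I[\|\rho\|^2]&\le C\,\I[T]+\oo,\label{I3}\\
2N\,\I[A_1+A_2]&\le-2\,\I[T]+C\,\I[\mathcal F]+\oo,\label{I4}
\end{align}
where $C$ does not depend on $N$.

Proof of \eqref{I1}: Let $\zeta(X)$ be real, smooth, and constant outside a compact set. By \eqref{Dw},
\begin{equation}\label{vir}
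\ip{\cL w+f,\zeta^2\bar w}=-\beta h\frac d{d\tau}\int\zeta^2w_1w_2+\beta h\int(B\cdot\nabla_X\zeta^2)w_1w_2 .
\end{equation}
Take $\zeta=1$, and note that $\ip{\cL w,\bar w}=A_1-A_2$. Since $g_1$ is odd and $g_2$ is even in $y$, we have $h|\int w_1w_2|\lesssim(ME)^{1/2}+hE$. Apply $\I$ to \eqref{vir} and integrate by parts in $\tau$.

Proof of \eqref{I2}: Given $\eta>0$, choose $0\le\zeta\le1$ with $\zeta=1$ for $d\ge\eta$ and $\zeta=0$ for $d\le\eta/2$. For large $\tau$, we have $w=w^\perp$ and $Z=0$ on the support of $\zeta$. Hence $\I$ of the right side of \eqref{vir} is $\oo$, while
\[
\ip{\cL w,\zeta^2\bar w}=\int\zeta^2(|h\nabla_Xw_1|^2+Vw_1^2)-\int\zeta^2(|h\nabla_Xw_2|^2+Vw_2^2)+O(C_\eta h)E .
\]
It follows that $\I[\int\zeta^2(|w|^2+|h\nabla_Xw|^2)]\le C\,\I[Y_2]+\oo$, with $C$ independent of $\eta$. The region $d\le\eta$ contributes at most $\eta E$ to $\mathcal F$, and $\eta$ is arbitrary.

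Proof of \eqref{I3}: Since $Q$ and $S$ do not depend on $\tau$, the equation \eqref{Dw} gives
\[
\beta h\frac d{d\tau}\int_\Sigma a\rho=\ip{\cL w+f,\chi(iaQ-\rho S)}+O(h^\infty)\|w\|^2 .
\]
We have $h\|a\|\|\rho\|\lesssim(ME)^{1/2}$, so $\I$ of the left side is $\oo$. Now use \eqref{F3}.

Proof of \eqref{I4}: Since $\ip{\cL w,i\cL w}=0$, the singular term drops out of the energy identity, and
\[
\frac d{d\tau}\ip{\cL w,w}=\ip{[D,\cL]w,w}-\frac2\beta\ip{\cL w,iPw}.
\]
Apply $\I$, integrate by parts, and use \eqref{F2}.

We now combine the claims. By \eqref{I1}, \eqref{I2}, \eqref{I4}, and \eqref{F1},
\[
(4cN-C)\,\I[Y_2]+2\,\I[T]\le\oo .
\]
Fix $N_0$ with $4cN_0>C+1$. For $N\ge N_0$, both $\I[Y_2]$ and $\I[T]$ are $\oo$. By \eqref{I3}, so is $\I[\|\rho\|^2]$. Then \eqref{F1} and \eqref{I1} give
\[
c\,\I[Y_1]\le\I[A_2]+C\,\I[\|\rho\|^2]+\oo\le\oo .
\]
Thus $\I[E]$ is $\oo$, and \eqref{Gar} follows by taking $\eta=1/2$.
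\end{proof}

\subsection{The low modes}
It remains to remove $M$ from the right side of \eqref{Gar}.

\begin{proof}[Proof of Lemma~\ref{L06}]
Identify $\cN$ isometrically with $\R\oplus N\Sigma$. For a smooth section $e(\tau,\theta)$ of $\cN$, let
\[
e^1=L^{-1}(i\beta\partial_\tau e-L_1e),\qquad |e|_3=\sum_{j\le3}\|\partial_\tau^je\|_{H^{3-j}(\Sigma)} .
\]
The function $e^1$ is well defined by Lemma~\ref{L04} and $i\cN\subset\cN^\perp$. From \eqref{Dexp} and \eqref{Lexp}, we obtain
\[
P\bigl(\chi(e+he^1)\bigr)=h\chi\bigl(i\beta(\partial_\tau-1)e^1-L_1e^1+\Delta_\Sigma e-L_2e-L^\sharp e\bigr)+O(h^{2-})|e|_3
\]
in $L^2$. Write the expression in the parentheses on the right as $\cP e+e^2$, with $\cP e\in\cN$ and $e^2\in\cN^\perp$. Then $\|e^2\|\lesssim\tau^K|e|_3$.

Since $\Pi L^\sharp\Pi=0$, the coefficients of $\cP$ do not depend on $\tau$. Its second-order part is $\Delta_\Sigma+\beta^2\Pi\,iL^{-1}i\,\partial_\tau^2$. By \eqref{gen}, the endomorphism $\Pi\,iL^{-1}i$ is a positive scalar on $\R$ and a negative scalar on $N\Sigma$. Hence $\cP$ is admissible.

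We have $\ip{\chi w,\cP e}=\ip{g,\cP e}$ and $|\ip{\chi w,e^2}|\lesssim E^{1/2}\|e^2\|$. The symmetry of $P$ therefore implies
\begin{equation}\label{test}
\Bigl|\int\ip{hg,\cP e}\,d\tau\Bigr|\lesssim\int\bigl(\|Pw\|+h^{1/2}E^{1/2}\bigr)|e|_3\,d\tau .
\end{equation}

By Lemma~\ref{L02}, for all $N$ outside a countable set, $\cP(s)$ is invertible on the line $\operatorname{Re}s=-N$. Fix such an $N\ge N_0$. From here on, the constants depend on $N$. Let $\Gamma=e^{-N\tau}hg$, extended by zero to $\R\times\Sigma$. Let $\mathsf P_R$ be the spectral projection on time frequencies at most $R$ in absolute value and eigenvalues of $-\Delta_\Sigma$ at most $R^2$.

Using the Fourier transform in $\tau$, we solve $\cP e=e^{-N\tau}\mathsf P_R\Gamma$ with
\[
\int e^{2N\tau}|e|_3^2\,d\tau\le C_R\|\mathsf P_R\Gamma\|^2 .
\]
For this $e$, the left side of \eqref{test} equals $\|\mathsf P_R\Gamma\|^2$. Thus
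\begin{equation}\label{low}
\|\mathsf P_R\Gamma\|^2\le C_R\,\I[\|Pw\|^2]+C_Re^{-\tau_0}\,\I[E].
\end{equation}

For the complementary part, \eqref{basic} gives $\|\Gamma\|_{L^2H^1}^2\lesssim\I[E]$. Pairing \eqref{Dw} with $\chi e$, for a section $e$ of $\cN$ independent of $\tau$, and using \eqref{F4}, we also get
\[
\|\partial_\tau\Gamma\|_{L^2H^{-1}}^2\lesssim\I[E+\|Pw\|^2].
\]
If $\varsigma$ is the time frequency and $\ell^2$ is an eigenvalue of $-\Delta_\Sigma$, then $\ip{\ell}^2+\varsigma^2\ip{\ell}^{-2}\ge\max\{\ell^2,2|\varsigma|\}$. Consequently, for $R\ge1$,
\begin{equation}\label{high}
\|(I-\mathsf P_R)\Gamma\|^2\le\frac CR\,\I[E+\|Pw\|^2].
\end{equation}

Finally, $\I[M]\lesssim\|\Gamma\|^2+e^{-2\tau_0}\I[E]$. Insert \eqref{low} and \eqref{high} into \eqref{Gar}. Choosing first $R$ and then $\tau_0$ large, we absorb $\I[E]$ and obtain $\I[E]\lesssim\I[h^{-2}\|Pw\|_h^2]$. The lemma follows from \eqref{basic}.
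\end{proof}

\begin{proof}[Proof of Lemma~\ref{L01}]
Let $\Omega$ be the unitary map $w\mapsto u$ obtained by composing $\mathcal U$, the multiplication by $e^{i\Phi/h}$, and \eqref{lens}. The function $\Phi-\sqrt\alpha|X|^2/2$ has compact support. Hence $\Omega$ and $\Omega^{-1}$ are bounded by a power of $1/|t|$ on $H^1$ and, by duality, on $H^{-1}$. Set $u_a=\Omega Z$.

On the support of $\chi$, the quantities $\varphi/h$, $\psi/h$, $\Phi/h$, $J-1$, and $U/Q-1$ are $O(h^{1-})$, together with their derivatives in layer coordinates. Since $Z$ solves \eqref{weq} up to $O(h^\infty)$, this proves (i). Part (ii) follows from $Z=\chi Q(1+O(h^{1-}))$ and the smoothness of $\chi_*^{p-1}$ and $\chi_*^\gamma$.

For (iii), let $N$ be as in Lemma~\ref{L06}, and let $\|\cdot\|_{-h}$ be the norm dual to $\|\cdot\|_h$. Given $f$, the functional $Pw'\mapsto\int\ip{f,w'}\,d\tau$, defined for test functions $w'$, is bounded with respect to the Hilbert norm $\I[h^{-2}\|\cdot\|_h^2]^{1/2}$. Extend it by zero on the orthogonal complement of its domain. By the Riesz theorem and the symmetry of $P$, we obtain a distributional solution of $Pw=f$ on $\{\tau>\tau_0\}$. It is linear in $f$, and
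\[
\int_{\tau_0}^\infty h^{2-2N}\|w\|_{-h}^2\,d\tau\le C\int_{\tau_0}^\infty h^{-2-2N}\|f\|_{-h}^2\,d\tau .
\]
The constant does not change when $\tau_0$ is increased. Now
\[
(i\partial_t+\Delta+F'(u_a))\Omega=\lambda^{-2}h\,\Omega P,
\]
and $h$, $\lambda$, and $\dot\tau$ are constant multiples of powers of $|t|$. Since the allowed values of $N$ are dense in $[N_0,\infty)$, we obtain (iii) with $K$ independent of $\nu$.
\end{proof}

\section{Necessity of the profile equation}\label{sec07}

\begin{proof}[Proof of necessity in Theorem~\ref{T01}]
Let $u$ satisfy \eqref{conv}, and define $v$ by \eqref{lens}. For $Y\in C_c^\infty(\R^n,\R^n)$, put $\mathcal J=h\operatorname{Im}\int\bar v\,Y\cdot\nabla_Xv$. The local momentum identity, which holds for $H^1$ solutions, reads for \eqref{veq} as
\begin{align*}
\beta(\partial_\tau\mathcal J+\mathcal J)={}&2h^2\operatorname{Re}\int\partial_aY_b\,\partial_a\bar v\,\partial_bv-\frac{h^2}2\int|v|^2\Delta_X\dive Y\\
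&-\int|v|^2\,Y\cdot\nabla_XV_0-\frac{p-1}{p+1}h^{m(p-1)/2}\int|v|^{p+1}\dive Y .
\end{align*}
By \eqref{conv}, we may replace $v$ with the real function $h^{-m/2}\chi_0Q(\xi/h)$ in $\mathcal J$ and on the right side, making an error which tends to zero. Thus $\mathcal J\to0$. By \eqref{Poh}, the normal part of $\dive Y$ cancels between the first and the last terms, and the right side converges to
\[
-\frac{\|Q_1\|^2}\sigma\int_\Sigma\bigl(V_0^\sigma\dive_\Sigma Y+Y\cdot\nabla_XV_0^\sigma\bigr).
\]
Integrating the identity over $[\tau,\tau+1]$ and letting $\tau\to\infty$, we see that this limit vanishes. The last integral is the first variation of $\int_\Sigma V_0^\sigma$, and \eqref{prof} follows.
\end{proof}

\section{Existence of profiles}\label{sec08}

\begin{proof}[Proof of Theorem~\ref{T02}]
A minimal submanifold of the sphere of radius $R$ satisfies $H=-kX/R^2$ and $X^\perp=X$. Then \eqref{prof} reduces to $k(1-R^2)=2\sigma R^2$, which proves (i).

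For (ii), we use a shooting argument in the spirit of Angenent \cite{An}. Here $k=n-1\ge2$. Consider hypersurfaces of revolution
\[
X=e^x(\mathbf e\cos l,\sin l),\qquad \mathbf e\in S^{n-2},\quad x<0,\quad |l|<\pi/2 .
\]
Such a hypersurface satisfies \eqref{prof} if and only if its generating curve is a geodesic for the length element $W_1(x)W_2(l)(dx^2+dl^2)^{1/2}$, where
\[
W_1=e^{kx}(1-e^{2x})^\sigma,\qquad W_2=\cos^{k-1}l .
\]
With a dot denoting the derivative with respect to the Euclidean arc length $s$, the equations are
\[
\dot l=\cos\vartheta,\qquad\dot x=\sin\vartheta,\qquad\dot\vartheta=a(x)\cos\vartheta+b(l)\sin\vartheta,
\]
where $a=W_1'/W_1$ and $b=(k-1)\tan l$. They imply
\begin{equation}\label{mono}
\frac d{ds}(W_1\cos\vartheta)=-W_1b\sin^2\vartheta,\qquad \frac d{ds}(W_2\sin\vartheta)=W_2a\cos^2\vartheta .
\end{equation}
The function $a$ decreases from $k$ to $-\infty$. At its zero $x_*$, we have
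\[
\Lambda=-a'(x_*)=2k+k^2/\sigma>2k+2,
\]
because $\sigma<1+k/2\le k^2/2$. The lines $x=x_*$ and $l=0$ are geodesics.

Start from $(l,x,\vartheta)=(0,x_0,0)$, with $x_0<x_*$. Let $\mathcal S$ be the set of $x_0$ for which there is $s_1>0$ with $l>0$ on $(0,s_1)$, $l(s_1)=0$, and $0<\vartheta<\pi$ on $(0,s_1]$. By \eqref{mono}, along such an arc $\cos\vartheta$ changes sign exactly once, at the maximum $l_1$ of $l$. In particular, $\cos\vartheta(s_1)<0$. Since also $\dot\vartheta(0)>0$, the set $\mathcal S$ is open.

\emph{Step 1: $\mathcal S$ contains all sufficiently negative $x_0$.} The Jacobi equation along $l=0$ is $(W_1j')'+(k-1)W_1j=0$. The integral $\int dx/W_1$ diverges at both ends of $(-\infty,0)$. Hence there are cutoffs approximating $1$ on which the form $\int W_1(j'^2-(k-1)j^2)$ is negative, and there is a pair of conjugate points. Choose an interval $(x',x'')$ containing them, with $x'<x_*$. By Sturm's theorem, every nontrivial Jacobi field changes sign in this interval. Thus every geodesic with $(l,\vartheta)$ sufficiently close to $(0,\pi/2)$ at $x=x'$ meets $l=0$ before $x''$, while $\vartheta$ stays close to $\pi/2$.

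As long as $x\le x'$, we have $0<a(x')\le a\le k$, and $W_2\sin\vartheta$ increases. After a fixed short time, it exceeds a positive constant independent of $x_0\le x'-1$. Therefore, $(l,\vartheta)$ stays in a fixed compact subset of $(-\pi/2,\pi/2)\times(0,\pi)$ until $x$ reaches $x'$, which takes a time at least $x'-x_0$. Since $W_2\sin\vartheta\le1$, by \eqref{mono} there is a unit time interval on which $\int\cos^2\vartheta\lesssim(x'-x_0)^{-1}$. On this interval, $\cos\vartheta$ is uniformly small, and the equation for $\vartheta$ then shows that $l$ is small. So $W_2\sin\vartheta$ is close to $1$ there, and by monotonicity also at $x=x'$. Hence the geodesic returns to $l=0$ with $\vartheta\in(0,\pi)$ throughout.

\emph{Step 2: $\mathcal S$ contains no $x_0$ close to $x_*$.} As $x_0\to x_*$, the quotient $(x-x_*)/(x_*-x_0)$, viewed as a function of $l$, converges in $C^1_{\rm loc}([0,\pi/2))$ to the solution of
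\[
(W_2j')'+\Lambda W_2j=0,\qquad j(0)=-1,\quad j'(0)=0 .
\]
If the claim fails, then $\eta=W_2j'\ge0$ on $[0,\pi/2)$. The function $j_0=\sin^2l-1/(k+1)$ solves the same equation with $2k+2$ in place of $\Lambda$, and $\eta_0=W_2j_0'>0$ on $(0,\pi/2)$. The Wronskian $\mathcal W=(\eta'\eta_0-\eta\eta_0')/W_2$ satisfies
\[
\mathcal W(0)=0,\qquad \mathcal W'=-(\Lambda-2k-2)\eta\eta_0/W_2 .
\]
Since $j''(0)>0$, it follows that $\mathcal W\le-c<0$ near $\pi/2$. There, $(\eta/\eta_0)'\le-c/(W_2j_0'^2)$, and the right side is not integrable. This contradicts $\eta\ge0$.

\emph{Step 3: Compactness.} Let $x_0\in\mathcal S$ range over a compact subset of $(-\infty,x_*)$. By the monotonicity of $x$ and of the two branches of $l$, the arcs have bounded length. Their initial behavior shows that $l_1\ge c$, and that $W_2\sin\vartheta\ge c$ at some point before the maximum of $l$.

Choose $x_R<0$ so that $a\le-R$ for $x\ge x_R$. On the part of the descending branch where $x\ge x_R$, we have $\dot\vartheta\ge R|\dot l|$. Thus $l$ decreases there by at most $\pi/(2R)$. For a fixed large $R$, it follows that $l$ decreases by at least $c/2$ while $x\le x_R$. At some point of this portion, $W_1|\cos\vartheta|\ge c'>0$. By \eqref{mono}, this quantity increases afterward. Hence $W_1(x(s_1))\ge c'$, and the arcs stay away from $x=0$.

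Let $x_1$ be the value of $x$ at the maximum of $l$, and put $a_-=\max\{0,-a(x_1)\}$. Integrating the second identity in \eqref{mono} along the ascending branch gives $W_2(l_1)\ge c-Ca_-$. If $a_->0$, then $a\le-a_-$ on the descending branch, and integrating along it gives
\[
W_2(l_1)\ge a_-\int W_2\cos^2\vartheta\,ds\ge c\,a_- .
\]
In the last step, we applied the Cauchy--Schwarz inequality on the portion $l\le\min\{l_1,\pi/4\}$. The two bounds show that $W_2(l_1)$ is bounded below, so the arcs stay away from $l=\pi/2$.

\emph{Step 4: The closed geodesic.} By Steps~1 and~2, the open set $\mathcal S$ has a boundary point $x_0\in(-\infty,x_*)$. By Step~3, the corresponding geodesic has a nontrivial arc $[0,s_1]$ with
\[
l\ge0,\qquad l(s_1)=0,\qquad 0\le\vartheta\le\pi,\qquad\vartheta(s_1)\ge\pi/2 .
\]
An interior zero of $l$ would be tangential, forcing the geodesic to be the line $l=0$. At an interior point with $\vartheta\in\{0,\pi\}$, we would have $\dot\vartheta=0$ and thus $a=0$, forcing it to be the line $x=x_*$. Both are impossible. Since $x_0\notin\mathcal S$, we conclude that $\vartheta(s_1)=\pi$.

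The arc is embedded, because $x$ is strictly increasing along it, and it meets $l=0$ orthogonally at both ends. Together with its reflection across $l=0$, it forms a smooth simple closed geodesic. Its rotation is the required hypersurface.
\end{proof}

\end{document}
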